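\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{setup}[tm]{Set-up}
\theoremstyle{definition}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{ex}[tm]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\m}[1]{\mathcal{#1}}
\newcommand{\w}[1]{\widetilde{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spec}{Spec}

\title{Finite monodromy in non-abelian cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
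We prove that the monodromy of a smooth projective family on a component of a character variety of its fiber is finite exactly when the harmonic energy is flat. We deduce the Ekedahl--Shepherd-Barron--Taylor conjecture for the isomonodromy foliations of such families, in every dimension and for every connected reductive group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper establishes Theorem \ref{main}, which tells when the fundamental group of the base of a smooth projective family acts through a finite group on a character variety of the fiber. It is the non-abelian counterpart of two classical facts: a polarized integral variation of Hodge structure with flat Hodge filtration has finite monodromy, and so does a Gauss--Manin connection with vanishing $p$-curvatures (N. Katz \cite{ka72}).

T. Ekedahl, N. Shepherd-Barron and R. Taylor \cite{esbt} conjectured that a foliation whose reductions are closed under $p$-th powers has algebraic leaves; see also \cite{bost}. Corollary \ref{esbt} proves this for the isomonodromy foliations of all smooth projective families. The closest earlier result, due to Y. H. J. Lam and D. Litt \cite{ll}, gives finiteness of the action on the integral points of the character variety. Remark \ref{earlier} compares the two results.

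In the abelian case, a flat Hodge metric puts the monodromy in a compact group, and the integral lattice then makes it finite. On a character variety the role of the Hodge metric is played by the energy of harmonic bundles. The difficulty is to find a substitute for the lattice. Integral points would serve if they were Zariski dense, but for isolated points this is already Simpson's integrality conjecture. We use a class in $K_2$ instead.

Section \ref{review} collects what we need about the moduli spaces. Proposition \ref{curves} reduces the questions to subvarieties of the character variety of a curve, and Lemma \ref{sympl} shows that these subvarieties are symplectic. Proposition \ref{var} computes the variation of the energy. Lemma \ref{growth} compares the energy with the distance to the boundary in a projective compactification; it implies that a group preserving the energy lies in a linear algebraic group.

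The main theorem is stated and proved in \S\ref{fin}. In \S\ref{k2} we lift the symplectic form to a monodromy invariant class in $K_2$ of the function field. The key point is Lemma \ref{torus}: such a class cannot be fixed by an element of infinite order in an algebraic torus. This gives the finiteness Theorem \ref{discrete}. In \S\ref{pcurv} we pass from the $p$-curvature to the energy by degenerating connections to Higgs bundles. The proof is completed in \S\ref{pf}. Corollary \ref{liou} shows that the monodromy is always finite over bases such as $\Gm$ or an abelian variety.

\subsection{Notation}\label{notation}$\;$

Varieties are reduced, separated and of finite type over $\CC$, and moduli spaces are taken with their reduced structure. Topological terms refer to the classical topology unless we say ``Zariski''. For an abelian group $A$ we write $A_\QQ=A\otimes\QQ$.

Let $\m F$ be an algebraic foliation on a smooth irreducible variety, and choose a model over a finitely generated ring $R\subseteq\CC$. Call a closed point of $\Spec R$, of residue characteristic $p$, \emph{good} if the reduction of $\m F$ at it is closed under $p$-th powers. We say that $\m F$ is \emph{$p$-closed at almost all primes} if all closed points of a dense open subset of $\Spec R$ are good, and \emph{$p$-closed at a dense set of primes} if the good points are Zariski dense. Both properties are independent of the model and are inherited by \'etale pull-backs.

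\section{Non-abelian cohomology in families: review and complements}\label{review}

Our reference for the moduli spaces is \cite{si1,si2}. The results of this section are known, or are variants of known ones; we prove them in the form we need. Throughout the paper we work in the following

\begin{setup}\label{setup}
Let $S$ be a smooth connected variety with a base point $s$ and universal cover $\w S$. Let $X\to S$ be a smooth projective morphism with connected fibers of dimension $d\ge1$, and let $h$ be the first Chern class of a relatively ample line bundle. Let $G\subseteq GL_r$ be a connected reductive group.
\end{setup}

For $t\in\w S$, we write $X_t$ for the fiber over the image of $t$. Traces are taken in the given representation of $G$.

\subsection{The moduli spaces and the isomonodromy foliation}\label{moduli}$\;$

The group $\pi_1(S,s)$ acts on the affine variety
\[
M_B=M_B(X_s,G)={\rm Hom}(\pi_1(X_s),G)/\!/G .
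\]
We identify a point of $M_B$ with a semisimple representation $\rho$. We use the following results of \cite[\S\S6--9]{si2}; see also \cite[\S8]{si3}.

The relative de Rham moduli space $M_{dR}(X/S,G)$ is a variety over $S$, and the Riemann--Hilbert correspondence identifies its analytification with $(\w S\times M_B)/\pi_1(S,s)$. The image of $\w S\times\{\rho\}$ is the \emph{leaf through $\rho$}. If $Z$ is an irreducible component of $M_B$, then the image $\m Z$ of $\w S\times Z$ is an irreducible component of $M_{dR}(X/S,G)$. The leaves define an algebraic foliation $\m F_Z$ on the smooth locus of $\m Z$, the \emph{isomonodromy foliation}. The stabilizer of $Z$ has finite index in $\pi_1(S,s)$. We denote its image in ${\rm Aut}(Z)$ by $\Gamma_Z$.

For $t\in\w S$ and $\rho\in M_B$, the flat bundle on $X_t$ with monodromy $\rho$ has a pluriharmonic metric \cite{co,si0}. Its connection decomposes as $\partial+\db+\theta+\theta^*$, where $\partial+\db$ is unitary and annihilates $\theta$, and $(\db,\theta)$ is a Higgs bundle. This gives a homeomorphism
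\begin{equation}\label{nah}
M_B\simeq M_{Dol}(X_t,G)
\end{equation}
onto the Dolbeault moduli space, compatible with pull-backs, direct sums and extension of the structure group. For $\lambda\in\CC^*$, the $G$-connection
\begin{equation}\label{twistor}
\partial+\db+\lambda^{-1}\theta+\lambda\theta^*
\end{equation}
is flat. Its monodromy $\rho^\lambda\in M_B$ is holomorphic in $\lambda$, and $\rho^1=\rho$.

\begin{lm}\label{comp}
{\rm ({\bf Irreducible components})}
The homeomorphism {\rm(\ref{nah})} maps irreducible components onto irreducible components.
\end{lm}

\begin{proof}
This holds for any homeomorphism of varieties. Let $M$ be a variety, and let $B\subseteq M$ be a connected open subset which is a topological manifold. The singular locus of $M$ meets $B$ in a closed subset of real codimension at least two, so it does not disconnect $B$. Hence $B$ meets only one irreducible component. It follows that the irreducible components of $M$ are the closures of the connected components of the locus where $M$ is a topological manifold.
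\end{proof}

We attach two quantities to $t$ and $\rho$. The form $i\tr(\theta\wedge\theta^*)$ is closed, and the \emph{energy} is
\[
E(t,\rho)=\int_{X_t} i\tr(\theta\wedge\theta^*)\wedge h^{d-1}\ \ge 0 .
\]
It is invariant under the diagonal action of $\pi_1(S,s)$ on $\w S\times M_B$. Next, let $\xi\in T_t\w S$, with Kodaira--Spencer class $\kappa(\xi)\in H^1(X_t,T_{X_t})$. View the symmetric tensor $q=\tr\theta^2$ as a morphism $T_{X_t}\to\Omega^1_{X_t}$, so that $q\cdot\kappa(\xi)\in H^1(X_t,\Omega^1_{X_t})$. The \emph{quadratic Hamiltonian} of $\xi$ is
\[
H_\xi(\rho)=\int_{X_t}(q\cdot\kappa(\xi))\wedge h^{d-1}.
\]
It factors through the Hitchin morphism, and it is a regular function on $M_{Dol}(X_t,G)$.

\subsection{Restriction to curves}\label{restr}$\;$

\begin{pr}\label{curves}
{\rm ({\bf Restriction to curves})}
Zariski locally on $S$, there are a smooth projective family $C\to S$ of connected curves of genus at least two and an $S$-morphism $\iota:C\to X$ such that:
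\begin{enumerate}
\item the induced morphism $j:M_B\to M_B(C_s,GL_r)$ is finite and $\pi_1(S,s)$-equivariant, and it is also algebraic on the de Rham and Dolbeault spaces;
\item up to a positive constant, $E$ and $H_\xi$ are the pull-backs by $j$ of the corresponding functions for $C/S$.
\end{enumerate}
\end{pr}

\begin{proof}
Intersect $d$ general relative hypersurfaces of large degree in $X\times\mathbb P^1$, and shrink $S$ around the given point. By the Lefschetz theorem, $\pi_1(C_s)\to\pi_1(X_s)$ is surjective, so $M_B\to M_B(C_s,G)$ is a closed embedding. The morphism $M_B(C_s,G)\to M_B(C_s,GL_r)$ is finite by \cite{vi}. The rest of (1) is functoriality.

The class $\iota_*[C_t]$ is dual to a positive multiple of $h^{d-1}$, and a pluriharmonic metric pulls back to a harmonic one. This proves (2) for $E$. The two Kodaira--Spencer classes have the same image in $H^1(C_t,\iota^*T_{X_t})$, so $\iota^*(q\cdot\kappa_X(\xi))=\iota^*q\cdot\kappa_C(\xi)$. This proves (2) for $H_\xi$.
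\end{proof}

Let $\Sigma$ be a smooth projective curve of genus at least two. The irreducible representations form a smooth open subset $N_n\subseteq M_B(\Sigma,GL_n)$. It carries Goldman's symplectic form \cite{go}, given by the cup product and the trace on $H^1(\Sigma,\End\rho)$. It is also hyperk\"ahler \cite{hi,fu}: the complex structures $I$ and $J$ are the Dolbeault and the Betti ones, and Goldman's form is a fixed nonzero multiple of $\omega_K+i\omega_I$.

Let $Z'\subseteq M_B(\Sigma,GL_r)$ be an irreducible closed subvariety. For each partition $r=r_1+\dots+r_k$, direct sum defines a morphism with finite fibers
\begin{equation}\label{sigma}
\sigma:N=N_{r_1}\times\dots\times N_{r_k}\longrightarrow M_B(\Sigma,GL_r).
\end{equation}
The images of these morphisms cover the target. We can therefore choose a partition and an irreducible component $Y$ of $\sigma^{-1}(Z')$ that dominates $Z'$. We call $Y$ a \emph{splitting} of $Z'$. Let $\Omega$ be the sum of the Goldman forms of the factors of $N$.

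\begin{lm}\label{sympl}
If $Z'$ is also Zariski closed in $M_{Dol}(\Sigma,GL_r)$, then the restriction of $\Omega$ to $Y$ is nondegenerate at a general point.
\end{lm}

\begin{proof}
The set $\sigma^{-1}(Z')$ is closed and analytic in $N$ for both $I$ and $J$. Its two singular loci are closed and nowhere dense in it, and $Y$ contains a nonempty open subset of it. So there is a point near which $Y$ is a complex submanifold for both structures. The tangent space there is stable under $I$ and $J$, and $\Omega(v,Iv)\ne0$ for every nonzero vector $v$.
\end{proof}

If $Z$ is an irreducible component of $M_B$, then the lemma applies to $Z'=j(Z)$. Indeed, $j(Z)$ is closed because $j$ is finite, and it is constructible in the Dolbeault space by Lemma \ref{comp}.

\subsection{The variation of the energy}$\;$

Part (1) below is the classical first variation formula. Part (2) is the equivariant form of a theorem of I. Kim, X. Wan and G. Zhang \cite{kwz}, which refines one of D. Toledo \cite{to}. We derive both from the Siu--Sampson identity.

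\begin{pr}\label{var}
{\rm ({\bf First and second variation})}
For each $\rho\in M_B$, the function $E=E(\cdot,\rho)$ on $\w S$ is smooth, and:
\begin{enumerate}
\item $\partial_\xi E=c\,H_\xi(\rho)$, where $c$ is a nonzero constant;
\item the bounded function $-1/(1+E)$ is plurisubharmonic.
\end{enumerate}
\end{pr}

\begin{proof}
By Proposition \ref{curves}, we may assume that $X=C$ is a family of curves and $G=GL_r$. The harmonic metric of an irreducible representation is unique up to a scalar, and by the implicit function theorem it can be chosen to depend smoothly on the curve. Taking direct sums, we obtain locally on $\w S$ a smooth metric, on the flat bundle over the total space, which is harmonic on each fiber. Thus $E$ is smooth. For (1) and (2) we may assume that the base is a disk with coordinate $t$.

On the total space, write the flat connection as $\partial+\db+\theta+\theta^*$, with $\partial+\db$ unitary and $\theta$ of type $(1,0)$. Set $B=\db\theta$. Flatness gives
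\[
\partial\theta=0,\qquad \partial\theta^*=-B,\qquad \db^{\,2}=-\theta^*\wedge\theta^* .
\]
Hence the form $\varepsilon=i\tr(\theta\wedge\theta^*)$ satisfies
\begin{equation}\label{siu}
\partial\varepsilon=i\tr(\theta\wedge B),\qquad
i\partial\db\varepsilon=\tr(B\wedge B)-2\tr(\theta\wedge\theta\wedge\theta^*\wedge\theta^*).
\end{equation}
Take local coordinates $(z,t)$ and write $\theta=a\,dz+b\,dt$. The form $B$ vanishes on the fibers, and $B^*=-B$. Therefore
\[
B=\beta\,dt\wedge d\bar z+\beta^*dz\wedge d\bar t+\beta'\,dt\wedge d\bar t,
\]
where $\beta\,d\bar z$ is a globally defined form on each fiber. The second identity in (\ref{siu}) becomes
\[
i\partial\db\varepsilon=2\big(|\beta|^2+|[a,b]|^2\big)\;i\,dz\wedge d\bar z\wedge i\,dt\wedge d\bar t .
\]
Integration along the fibers gives
\[
E=\int|a|^2,\qquad \partial_tE=-\int\tr(a\beta),\qquad \partial_t\partial_{\bar t}E\ge2\int|\beta|^2,
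\]
all integrals being taken against $i\,dz\wedge d\bar z$. By the Cauchy--Schwarz inequality, $2|\partial_tE|^2\le E\,\partial_t\partial_{\bar t}E$. This proves (2), since
\[
\partial_t\partial_{\bar t}\Big(\frac{-1}{1+E}\Big)=\frac{(1+E)\,\partial_t\partial_{\bar t}E-2|\partial_tE|^2}{(1+E)^3}.
\]

For (1), let $v$ be a smooth lift of $\partial_t$ of type $(1,0)$. On a fiber, $\mu=\db v$ represents $\kappa(\partial_t)$, and $\beta\,d\bar z=\theta(\mu)-\db(\theta(v))$. Since $\theta$ is holomorphic on the fiber, the last term contributes zero to $\int\tr(a\beta)$ by Stokes' theorem. What remains is the pairing of $\tr\theta^2$ with $\mu$.
\end{proof}

The next statement is a form of the non-abelian theorem of the fixed part; cf. \cite{jz,kp}.

\begin{cor}\label{fixed}
If the $\pi_1(S,s)$-orbit of $\rho$ is finite, then $E(t,\rho)$ is independent of $t$.
\end{cor}

\begin{proof}
The function $-1/(1+E)$ descends to a finite \'etale cover of $S$. It is bounded and plurisubharmonic, so it extends to a smooth compactification and is constant.
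\end{proof}

\subsection{The growth of the energy}$\;$

Fix a curve $\Sigma$ as in \S\ref{restr}, and write $E(\rho)$ for the energy on $M_B(\Sigma,GL_r)$. Choose generators $x_1,\dots,x_n$ of the coordinate ring of this variety, and set $\|\rho\|=1+\sum_i|x_i(\rho)|$.

\begin{lm}\label{growth}
{\rm ({\bf Energy and size})}
The ratio of $1+\sqrt{E(\rho)}$ and $1+\log\|\rho\|$ is bounded above and below by positive constants.
\end{lm}

\begin{proof}
Let $P=GL_r/U(r)$, a complete simply connected manifold of nonpositive curvature. Up to a constant factor, $E(\rho)$ is the least Dirichlet energy of a $\rho$-equivariant Lipschitz map $\w\Sigma\to P$, and it is attained by the harmonic metric. Let $a_1,\dots,a_m$ be a symmetric generating set of $\pi_1(\Sigma)$, and put
\[
\ell(\rho)=\inf_{x\in P}\max_i\,{\rm dist}(x,\rho(a_i)x).
\]
We compare both quantities with $1+\ell(\rho)$. Below, $c$ denotes constants independent of $\rho$.

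By the Bochner formula of \cite{es}, the energy density $e$ of the harmonic map satisfies $\Delta e\ge-ce$ on $\Sigma$. Hence $\sup e\le cE$, and $\ell\le c\sqrt E$. Conversely, triangulate $\Sigma$, map the vertices of $\w\Sigma$ equivariantly to the orbit of a point $x$, and extend by geodesic coning. By convexity of the distance in $P$, the resulting map has Lipschitz constant at most $c\max_i{\rm dist}(x,\rho(a_i)x)$. So $\sqrt E\le c\ell$.

Let $w(\rho)=(\rho(a_i))_i\in\End(\CC^r)^m$. Since the generating set is symmetric, $1+\ell(\rho)$ is comparable with the infimum of $1+\log|w|$ over the conjugates $w$ of $w(\rho)$. The $x_i$ are polynomials in $w$, so $\log\|\rho\|\le c(1+\ell)$.

For the converse, let $I_1,\dots,I_l$ be homogeneous generators of the conjugation invariants on $\End(\CC^r)^m$. The vectors of minimal length in their orbit form a closed cone, on which the only common zero of the $I_i$ is the origin. So $|w|\le c\max_i|I_i(w)|^{1/\deg I_i}$ on this cone. The orbit of $w(\rho)$ is closed because $\rho$ is semisimple, and hence it meets the cone. The $I_i(w(\rho))$ are polynomials in $x_1(\rho),\dots,x_n(\rho)$. Thus $\ell\le c(1+\log\|\rho\|)$.
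\end{proof}

\section{Finiteness of the monodromy}\label{fin}

We keep Set-up \ref{setup} and the notation of \S\ref{review}.

\subsection{The finiteness statement}$\;$

\begin{tm}\label{main}
{\rm ({\bf Finite monodromy in non-abelian cohomology})}
Let $Z$ be an irreducible component of $M_B(X_s,G)$. The following are equivalent.
\begin{enumerate}
\item The monodromy group $\Gamma_Z$ is finite.
\item The leaf through every point of $Z$ is Zariski closed in $M_{dR}(X/S,G)$.
\item The foliation $\m F_Z$ is $p$-closed at almost all primes.
\item The foliation $\m F_Z$ is $p$-closed at a dense set of primes.
\item The Hamiltonian $H_\xi$ vanishes on $Z$ for every tangent vector $\xi$ to $\w S$.
\item The energy $E(t,\rho)$ is independent of $t$ for every $\rho\in Z$.
\item The points with finite orbit are dense in some nonempty open subset of $Z$.
\end{enumerate}
\end{tm}

\begin{cor}\label{esbt}
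{\rm ({\bf The Ekedahl--Shepherd-Barron--Taylor conjecture for isomonodromy})}
Suppose that the isomonodromy foliation on each irreducible component of $M_{dR}(X/S,G)$ is $p$-closed at a dense set of primes. Then $\pi_1(S,s)$ acts on $M_B(X_s,G)$ through a finite group, and every leaf is algebraic.
\end{cor}

The corollary follows from the theorem because there are finitely many components.

\begin{rmk}\label{earlier}
({\bf Relation to earlier work})
Lam and Litt \cite{ll} treat $G=GL_r$. Assuming that the $p$-curvature of the isomonodromy foliation vanishes for infinitely many $p$, they show that $\pi_1(S,s)$ acts through a finite group on the \emph{integral} characters, and they deduce many cases of the conjecture. To pass from there to all characters, one wants the integral points to be Zariski dense. For results in this direction, see \cite{cl} in rank two and \cite{oa} on curves. Theorem \ref{main} uses no integrality. It also applies to one component at a time, with no hypothesis on its Galois conjugates, and to any $G$.

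The plan of going from the $p$-curvature to a Kodaira--Spencer map, and from there to a flat metric, is Katz's \cite{ka72}. Its non-abelian form is due to Lam and Litt; the non-abelian Kodaira--Spencer map was computed by T. Chen \cite{ch}. Our implications (4)$\Rightarrow$(5)$\Rightarrow$(6) follow this plan. We prove them directly, since we assume (4) on a single component only. The main new point is (6)$\Rightarrow$(1).

That the symplectic form of a character variety comes from $K_2$ is a theme of V. Fock and A. Goncharov \cite{fg}. Tame symbols were used to force eigenvalues to be roots of unity in \cite{ccgls}, for character varieties of $3$-manifolds.
\end{rmk}

\subsection{An invariant class in $K_2$}\label{k2}$\;$

We recall some facts from \cite{mi2}. For a field $F\supseteq\CC$, the group $K_2(F)=H_2(SL(F),\ZZ)$ is generated by the bilinear skew-symmetric symbols $\{a,b\}$, with $a,b\in F^*$. Up to a universal sign, $\{a,b\}$ is the class of the cycle
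\begin{equation}\label{cycle}
[g_1|g_2]-[g_2|g_1],\qquad g_1=\diag(a,a^{-1},1),\quad g_2=\diag(b,1,b^{-1}).
\end{equation}
There is a homomorphism $\dlog:K_2(F)_\QQ\to\Omega^2_{F/\CC}$ sending $\{a,b\}$ to $\dlog a\wedge\dlog b$. By transfer, $K_2(F)_\QQ$ is the subgroup of Galois invariants in $K_2(\ov F)_\QQ$.

\begin{pr}\label{class}
Let $Z'\subseteq M_B(\Sigma,GL_r)$ be an irreducible closed subvariety with function field $F$, and let $Y$ be a splitting of $Z'$. There is a class $\zeta\in K_2(F)_\QQ$ such that:
\begin{enumerate}
\item $\zeta$ is fixed by every orientation preserving mapping class that preserves $Z'$;
\item the pull-back of $\dlog\zeta$ to $Y$ is a nonzero constant times $\Omega|_Y$.
\end{enumerate}
\end{pr}

\begin{proof}
The generic point of $Z'$ determines a semisimple representation $\rho:\pi_1(\Sigma)\to GL_r(\ov F)$, up to conjugacy. The representation $\rho\oplus\rho^\vee$ has trivial determinant. Set
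\[
\zeta=(\rho\oplus\rho^\vee)_*[\Sigma]\in K_2(\ov F)_\QQ .
\]
It depends only on the conjugacy class of $\rho$. Let $\phi$ be an automorphism of $\pi_1(\Sigma)$ which fixes $[\Sigma]$ and preserves $Z'$. Let $\phi^*$ be any extension to $\ov F$ of the induced automorphism of $F$. The representations $\phi^*\rho$ and $\rho\circ\phi$ are semisimple with the same character, so they are conjugate. Hence $\phi^*\zeta=\zeta$. Taking $\phi$ to be the identity shows that $\zeta\in K_2(F)_\QQ$, and (1) follows.

The map $u(g)=dg\,g^{-1}$ is a $1$-cocycle on $GL_n(\ov F)$ with values in $\mathfrak{gl}_n\otimes\Omega^1_{\ov F/\CC}$. Its cup square with respect to the trace is the $2$-cocycle
\[
\omega(g_1,g_2)=\tr\big(u(g_1)\wedge g_1u(g_2)g_1^{-1}\big)=\tr(g_1^{-1}dg_1\wedge dg_2\,g_2^{-1}),
\]
with values in the trivial module $\Omega^2_{\ov F/\CC}$. It is additive on block diagonal matrices and is unchanged by inverse transposition. Its value on (\ref{cycle}) is $2\dlog a\wedge\dlog b$, so it induces $\pm2\dlog$ on $K_2(\ov F)$.

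Embed $\CC(Y)$ in $\ov F$, and write accordingly $\rho=\bigoplus\rho_i$. Then
\[
\dlog\zeta=\pm\sum_i\langle\rho_i^*\omega,[\Sigma]\rangle .
\]
Contracting $\rho_i^*u$ with a tangent vector to $Y$ gives the cocycle that represents the image of this vector in $H^1(\Sigma,\End\rho_i)$. So the $i$-th summand is twice the Goldman form of the $i$-th factor. This proves (2).
\end{proof}

\subsection{Groups that preserve the energy}$\;$

A discrete valuation $v$ of $F$, with residue field $F(v)$, has a tame symbol $\partial_v:K_2(F)_\QQ\to F(v)^*_\QQ$. It sends $\{a,b\}$ to the residue of $a^{v(b)}b^{-v(a)}$. We use Milnor's theorem \cite[Theorem 2.3]{mi1}: a class in $K_2(L(z))_\QQ$ whose tame symbols are trivial at all closed points of $\mathbb A^1_L$ comes from $K_2(L)_\QQ$.

\begin{lm}\label{torus}
{\rm ({\bf Tori and $K_2$})}
Let a torus $A$ of dimension $a\ge1$ act faithfully on an irreducible affine variety with function field $F$. Let $\gamma\in A$ generate a Zariski dense subgroup. If $\zeta\in K_2(F)_\QQ$ is fixed by $\gamma$, then the $2$-form $\dlog\zeta$ is degenerate.
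\end{lm}

\begin{proof}
Since the action is faithful, there are eigenfunctions $z_1,\dots,z_a\in F^*$ whose weights form a basis of the character lattice. They are algebraically independent over $L=F^A$, and $F=L(z_1,\dots,z_a)$. Write $\gamma^*z_i=\tau_iz_i$. By density, $\tau_1,\dots,\tau_a$ are linearly independent in $\CC^*_\QQ$.

\emph{Step 1: the tame symbol of $\zeta$ is trivial along every prime divisor of $\Spec L[z_1^{\pm1},\dots,z_a^{\pm1}]$.}
The divisors along which it is nontrivial form a finite set stable under $\gamma$. Their union is defined by a reduced Laurent polynomial $f$, and $\gamma^*f/f$ is a unit. As $\gamma^*f$ and $f$ involve the same monomials, this unit lies in $L$. Distinct monomials have distinct eigenvalues under $\gamma$. So $f$ is a monomial, and the set is empty.

\emph{Step 2: every class with the property of Step 1 has the form}
\begin{equation}\label{normal}
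\zeta=\zeta_0+\sum_k\{f_k,z_k\}+\sum_{i,k}n_{ik}\{z_i,z_k\},
\end{equation}
\emph{with $\zeta_0\in K_2(L)_\QQ$, $f_k\in L^*_\QQ$, and $(n_{ik})$ a skew-symmetric rational matrix.}
We use induction on $a$. Let $L'=L(z_1,\dots,z_{a-1})$, and let $f\in (L')^*_\QQ$ be the tame symbol of $\zeta$ along $z_a=0$. By Milnor's theorem, $\zeta'=\zeta-\{f,z_a\}$ comes from $K_2(L')_\QQ$. Let $D$ be a prime divisor of $\Spec L[z_1^{\pm1},\dots,z_{a-1}^{\pm1}]$. The tame symbol of $\zeta$ along $D\times\Gm$ is $\partial_D(\zeta')\,z_a^{-{\rm ord}_Df}$, and it is trivial. Hence ${\rm ord}_Df=0$ and $\partial_D\zeta'$ is trivial. So $f$ is an element of $L^*_\QQ$ times a monomial, and the induction hypothesis applies to $\zeta'$.

\emph{Step 3.}
Put $g_k=f_k\prod_iz_i^{2n_{ik}}\in F^*_\QQ$. By (\ref{normal}),
\[
0=\gamma^*\zeta-\zeta=\sum_k\{g_k,\tau_k\}+\sum_{i,k}n_{ik}\{\tau_i,\tau_k\}.
\]
Let $v$ be the valuation of a prime divisor on a normal projective model of $F$. Applying $\partial_v$ gives $\prod_k\tau_k^{v(g_k)}=1$ in $F(v)^*_\QQ$, hence in $\CC^*_\QQ$. So $v(g_k)=0$ for all $k$ and all such $v$, which means that $g_k\in\CC^*_\QQ$. Thus $n_{ik}=0$ and the $f_k$ are constants. It follows that $\dlog\zeta=\dlog\zeta_0$. The contraction of this form with $z_1\partial/\partial z_1$ is zero.
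\end{proof}

\begin{tm}\label{discrete}
{\rm ({\bf Energy preserving groups are finite})}
Let $\Sigma$ be a smooth projective curve of genus at least two. Let $Z'\subseteq M_B(\Sigma,GL_r)$ be an irreducible closed subvariety which is also Zariski closed in $M_{Dol}(\Sigma,GL_r)$. Let $\Gamma$ be a finitely generated group of orientation preserving mapping classes which preserves $Z'$ and the function $E|_{Z'}$. Then $\Gamma$ acts on $Z'$ through a finite group.
\end{tm}

\begin{proof}
Apply Lemma \ref{growth} to $\gamma\rho$ and to $\rho$. We find a constant $c$ and an integer $b$ such that
\begin{equation}\label{bound}
|x_i(\gamma\rho)|\le c\,\|\rho\|^b\qquad\text{for all }i,\ \gamma\in\Gamma,\ \rho\in Z'.
\end{equation}
The $x_i$ embed $Z'$ in $\mathbb A^n\subseteq\mathbb P^n$. Let $\ov{Z'}$ be the normalization of the closure. A regular function on $Z'$ which is $O(\|\rho\|^b)$ extends to a section of $\m O(b)$ on $\ov{Z'}$, so these functions form a finite dimensional space. By (\ref{bound}), the span $W$ of all the $\gamma^*x_i$ is finite dimensional, and the image $\Gamma'$ of $\Gamma$ in $GL(W)$ is bounded. As $W$ generates the coordinate ring, $Z'$ is a closed subvariety of $W^\vee$, and the Zariski closure of $\Gamma'$ acts faithfully on it.

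Suppose that $\Gamma'$ is infinite. By Schur's theorem on finitely generated linear torsion groups, it contains an element $\gamma$ of infinite order. The powers of $\gamma$ are bounded, so $\gamma$ is diagonalizable. After replacing it by a power, it generates a Zariski dense subgroup of a nontrivial torus. It fixes the class $\zeta$ of Proposition \ref{class}, so $\dlog\zeta$ is degenerate by Lemma \ref{torus}. On the other hand, a splitting $Y\to Z'$ is generically \'etale, so $\dlog\zeta$ is nondegenerate by Proposition \ref{class}.(2) and Lemma \ref{sympl}. This is a contradiction.
\end{proof}

\subsection{From the $p$-curvature to the Hamiltonians}\label{pcurv}$\;$

Let $k$ be an algebraically closed field of characteristic $p$, and let $(V,\nabla)$ be a bundle with a $\lambda$-connection on a smooth projective curve over $k$, where $\lambda\in k$. Its $p$-curvature
\[
\psi(v)=\nabla_v^p-\lambda^{p-1}\nabla_{v^p}\in\End V
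\]
is $p$-linear in the vector field $v$; see \cite[\S5]{ka70} and \cite{lp}. There is a unique quadratic differential $q_\nabla$ such that
\begin{equation}\label{q}
q_\nabla(v,v)^p=\tr\psi(v)^2 .
\end{equation}
Indeed, if $\lambda\ne0$, then $\psi(v)$ commutes with $\nabla$, so the right-hand side has zero derivative and is a $p$-th power. In this case $q_\nabla=\lambda^2q_{\nabla/\lambda}$. If $\lambda=0$, then $\nabla$ is a Higgs field $\theta$ and $q_\nabla=\tr\theta^2$.

\begin{lm}\label{charp}
Let $\pi:\m C\to U$ be a smooth projective family of curves over a smooth $k$-variety, and let $\eta$ be a nowhere vanishing vector field on $U$ with $\eta^p=0$. Let $\m G\subseteq T_{\m C}$ be the inverse image of the line spanned by $\eta$. Let $(V,\nabla)$ be a bundle on $\m C$ with a flat partial connection along $\m G$. Then, for every $u\in U(k)$, the connection $\nabla_u$ on the fiber $\m C_u$ satisfies
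\[
q_{\nabla_u}\cdot\kappa(\eta_u)=0\quad\text{in }H^1(\m C_u,\Omega^1_{\m C_u}).
\]
\end{lm}

\begin{proof}
The foliation $\m G$ is generated by vertical fields and by local lifts of $\eta$. Their $p$-th powers are vertical, so $\m G$ is closed under $p$-th powers. We can therefore define $\Psi(v)=\nabla_v^p-\nabla_{v^p}$ for all local sections $v$ of $\m G$. The formal identities of \cite[\S5]{ka70} show that $\Psi$ is a $p$-linear map to $\End V$, and that each $\Psi(v)$ commutes with $\nabla$.

It follows that the restriction of $\tr(\Psi(v)\Psi(v'))$ to $\m C_u$ has zero derivative, and so equals $Q(v,v')^p$ for a unique function $Q(v,v')$. By $p$-linearity, $Q$ is an $\m O_{\m C_u}$-bilinear form on $\m G|_{\m C_u}$. It restricts to $q_{\nabla_u}$ on $T_{\m C_u}$. Thus the morphism $q_{\nabla_u}:T_{\m C_u}\to\Omega^1_{\m C_u}$ extends to the middle term of
\[
0\longrightarrow T_{\m C_u}\longrightarrow\m G|_{\m C_u}\longrightarrow\m O_{\m C_u}\longrightarrow0 .
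\]
So it annihilates the class of this extension, which is $\kappa(\eta_u)$.
\end{proof}

In what follows, to \emph{localize} $S$ means to replace it by a connected finite \'etale cover $S'$ of a dense Zariski open subset. Then $\pi_1(S')$ has image of finite index in $\pi_1(S)$, and $\w{S'}\to\w S$ is a local isomorphism with dense image.

\begin{pr}\label{pH}
If $\m F_Z$ is $p$-closed at a dense set of primes, then every $H_\xi$ vanishes on $Z$.
\end{pr}

\begin{proof}
The number $H_\xi(\rho)$ is continuous in $\rho$, and by Proposition \ref{var} it is continuous in $\xi$. So we may localize $S$. It is then enough to prove the vanishing for $\xi$ at a general point $t\in S$ and for a dense set of $\rho\in Z$.

\emph{Step 1: a universal family.}
We may assume that $S$ has \'etale coordinates, that $\xi$ is a coordinate vector field, and that $C/S$ is as in Proposition \ref{curves}. Let $Y$ be a splitting of $Z'=j(Z)$. We may also assume that $\pi_1(S,s)$ preserves $Z$ and $Y$. Let $\m Z'$ be the image of $\m Z$ in $M_{dR}(C/S,GL_r)$. The flat bundle with fiber $Y$ is an irreducible component $\m Y$ of the inverse image of $\m Z'$ under the de Rham version of (\ref{sigma}), so it is algebraic.

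The morphisms $\m Z\to\m Z'\leftarrow\m Y$ are dominant, have finite fibers, and map leaves to leaves. Universal families of irreducible connections exist \'etale locally \cite[Theorem 4.7]{si1}. Hence there is a smooth irreducible affine variety $U$, with compatible \'etale morphisms to $\m Z$ and $\m Y$, such that $\m C=C\times_SU$ carries universal relative connections $(V_i,\nabla_i)$ of ranks $r_i$. We shrink $U$ so that its images meet no other component of $M_{dR}(X/S,G)$ or of $\sigma^{-1}(\m Z')$. Put $(V,\nabla)=\bigoplus(V_i,\nabla_i)$.

Let $\eta$ be the lift of $\xi$ to $U$ which is tangent to the leaves, and define $\m G$ as in Lemma \ref{charp}. Since $U$ is affine, the obstruction to extending $\nabla_i$ to an algebraic flat partial connection along $\m G$ is a section of the coherent sheaf $R^1\pi_*(\End V_i\otimes\Omega^\bullet_{\m C/U})$. The monodromy of $\nabla_i$ is irreducible and constant along $\eta$, so the extension exists analytically, locally on $U$. Thus the obstruction vanishes. We fix such an extension of $\nabla$.

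\emph{Step 2: degeneration to the Higgs bundle.}
Let $t\in S$ be such that $U_t\ne\emptyset$. The image of $U_t$ in $Z$ is dense. Take a point of $U_t$, with images $\rho\in Z$ and $(\rho_i)\in Y$, and let $\theta=\bigoplus\theta_i$ be the Higgs field of $\bigoplus\rho_i$ on $C_t$. By Proposition \ref{curves}.(2), we have to prove that
\begin{equation}\label{goal}
\tr\theta^2\cdot\kappa(\xi_t)=0\quad\text{in }H^1(C_t,\Omega^1_{C_t}).
\end{equation}

Consider the holomorphic family (\ref{twistor}). Since $\rho$ lies on no component other than $Z$, we have $\rho^\lambda\in Z$ for $\lambda$ near $1$. For such $\lambda$, the point $(\rho_i^\lambda)$ lies in $\sigma^{-1}(Z')$, and hence in $Y$. By the identity principle, it lies in the closure of $Y$ for all $\lambda\in\CC^*$, and in the image of $U_t$ for all $\lambda$ outside a discrete subset of $\CC^*$.

Multiplying these connections by $\lambda$ gives the $\lambda$-connections $(\db+\lambda\theta_i^*,\lambda\partial+\theta_i)$. As $\lambda\to0$, they converge to the stable Higgs bundles $(\db,\theta_i)$ in Simpson's moduli spaces of $\lambda$-connections \cite[\S4]{si3}. So the tuple of these Higgs bundles lies in the Zariski closure of the image of $\Gm\times U_t$ under $(\lambda,u)\mapsto(V_{i,u},\lambda\nabla_{i,u})_i$. Choose a curve through it which meets that image. After passing to a finite cover of the curve and shrinking, we obtain:
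\begin{itemize}
\item a smooth connected curve $T$, a point $0\in T$, and a regular function $\lambda$ on $T$ vanishing exactly at $0$;
\item a family of $\lambda$-connections $(V',\nabla')$ on $C_t$, parameterized by $T$, whose member at $0$ is $(\db,\theta)$;
\item a morphism $u:T\setminus\{0\}\to U_t$, and an isomorphism of $(V',\nabla'/\lambda)$ with $u^*(V,\nabla)$ over $T\setminus\{0\}$.
\end{itemize}

\emph{Step 3: reduction modulo $p$.}
Choose models for all these data over a finitely generated ring $R\subseteq\CC$, so that the smooth objects remain smooth and $H^1(C_t,\Omega^1)$ is free of rank one. Reduce at a good closed point, and extend scalars to an algebraic closure $k$ of the residue field. The vector field $\eta^p$ is tangent to the foliation, and it lifts $\xi^p=0$. So $\eta^p=0$.

By Lemma \ref{charp}, we have $q_{\nabla'_\tau}\cdot\kappa(\xi_t)=0$ for all $\tau\in T(k)$ other than $0$. By (\ref{q}), the map $\tau\mapsto q_{\nabla'_\tau}^{\,p}$ is a morphism from $T_k$ to the vector space $H^0(C_{t,k},(\Omega^1)^{\otimes 2p})$. The subset $\{q^p: q\cdot\kappa(\xi_t)=0\}$ is a linear subspace, since $k$ is perfect. So it also contains the value at $\tau=0$, which is $(\tr\theta^2)^p$. Thus (\ref{goal}) holds at every good closed point of $\Spec R$. These points are Zariski dense, so (\ref{goal}) holds.
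\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{pf}$\;$

\begin{proof}
We prove (1)$\Rightarrow$(2). Let $\rho\in Z$. Its orbit is finite, so its leaf is closed, and it suffices to show that the leaf contains a dense constructible subset. We may therefore localize $S$. We assume that $C/S$ is as in Proposition \ref{curves} and has a section, and that $\pi_1(S,s)$ fixes $\rho$ and the class of each irreducible summand $\rho_i$ of $j(\rho)$.

We have $\pi_1(C)=\pi_1(C_s)\rtimes\pi_1(S,s)$. The kernel of the surjection $\CC[\pi_1(C_s)]\to\End(\CC^{r_i})$ given by $\rho_i$ is stable under $\pi_1(S,s)$. So $\pi_1(C)$ acts on $\End(\CC^{r_i})$, and this action restricts to $\rho_i^{\oplus r_i}$ on $\pi_1(C_s)$. Taking sums, we get a local system on $C$ that restricts to $j(\rho)^{\oplus n}$, with $n=r!$. By \cite{de}, it comes from an algebraic flat bundle, which defines an algebraic section of $M_{dR}(C/S,GL_{rn})\to S$. The morphism $\rho'\mapsto j(\rho')^{\oplus n}$ has finite fibers. So the inverse image of this section in $M_{dR}(X/S,G)$ is a closed subvariety which is a finite disjoint union of closed leaves. The leaf through $\rho$ is one of its connected components.

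We prove (2)$\Rightarrow$(3). A foliation all of whose leaves are algebraic is, on a dense Zariski open subset, the relative tangent bundle of a smooth morphism \cite{bon}. This description persists at almost all primes, and a relative tangent bundle is closed under $p$-th powers.

The implication (3)$\Rightarrow$(4) is clear, (4)$\Rightarrow$(5) is Proposition \ref{pH}, and (5)$\Rightarrow$(6) is Proposition \ref{var}.(1).

We prove (6)$\Rightarrow$(1). Localize $S$ so that $C/S$ exists and $\pi_1(S,s)$ preserves $Z$. For $\gamma\in\pi_1(S,s)$, $t\in\w S$ and $\rho\in Z$, we have
\[
E(t,\gamma\rho)=E(\gamma^{-1}t,\rho)=E(t,\rho).
\]
The group $\pi_1(S,s)$ is finitely generated, and it acts on $Z'=j(Z)$ by orientation preserving mapping classes of $C_s$. By Proposition \ref{curves}.(2) it preserves the energy on $Z'$. As noted at the end of \S\ref{restr}, $Z'$ is Zariski closed in the Dolbeault space. By Theorem \ref{discrete}, a subgroup of finite index acts trivially on $Z'$. This subgroup acts on $\CC(Z)$ by automorphisms of the finite extension $\CC(Z)/\CC(Z')$. Hence $\Gamma_Z$ is finite.

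Finally, (1)$\Rightarrow$(7) is clear, and we prove (7)$\Rightarrow$(5). Let $\xi\in T_t\w S$. By Corollary \ref{fixed} and Proposition \ref{var}.(1), $H_\xi$ vanishes at every point with finite orbit, hence on a nonempty open subset of $Z$. By Lemma \ref{comp}, $Z$ is an irreducible subvariety of $M_{Dol}(X_t,G)$, and $H_\xi$ is regular on it. So $H_\xi$ vanishes on $Z$.
\end{proof}

\subsection{Bases over which the monodromy is always finite}$\;$

A polarized integral variation of Hodge structure over $\Gm$, or over an abelian variety, has finite monodromy. The same holds for non-abelian cohomology, with no hypothesis on the fibers.

\begin{cor}\label{liou}
Suppose that every bounded smooth plurisubharmonic function on $\w S$ is constant; for example, let $S$ be a semi-abelian variety. Then, for every smooth projective family $X/S$ and every $G$, the group $\pi_1(S,s)$ acts on $M_B(X_s,G)$ through a finite group, and all isomonodromy leaves are algebraic.
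\end{cor}

\begin{proof}
By Proposition \ref{var}.(2), condition (6) of Theorem \ref{main} holds on every component.
\end{proof}

The following example shows that, in Theorem \ref{discrete}, finiteness is not a formal consequence of boundedness. A mapping class can act on a subvariety as an irrational rotation when the symplectic form vanishes there.

\begin{ex}
Let a simple closed curve $\delta$ separate $\Sigma$ into subsurfaces $\Sigma_1$ and $\Sigma_2$ of positive genus. Let $\rho:\pi_1(\Sigma)\to SU(2)$ be irreducible on both, with $\rho(\delta)=\diag(a,a^{-1})$ and $a$ not a root of unity. For $z\in\CC^*$, let $\rho_z$ be obtained by conjugating the restriction of $\rho$ to $\Sigma_2$ by $\diag(z,1)$. By Schur's lemma, the $\rho_z$ are pairwise non-conjugate. The Dehn twist along $\delta$ acts on this curve by $z\mapsto a^{\pm2}z$. It has infinite order, and all its orbits on the curve are relatively compact.
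\end{ex}

\end{document}
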